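\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Lim}{\mathcal{L}}
\newcommand{\Liou}{\mathrm{Liou}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title[The Liouville measure of convex projective manifolds]{The ergodic components of the Liouville measure of a closed convex projective manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

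\begin{abstract}
We show that the Liouville measure of a compact quotient of an irreducible non-symmetric convex domain in $\RP^n$ has exactly $n$ ergodic components, one of which describes almost every geodesic. Strict convexity is not assumed. The components come from the curvature measures of the boundary, which turn out to be ergodic and mutually singular.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The geodesic flow of a closed hyperbolic manifold is ergodic for the Liouville measure. In the presence of flat pieces the situation is much harder, and for Riemannian manifolds of nonpositive curvature and rank one ergodicity is a classical problem. We solve the corresponding problem for closed convex projective manifolds, by finding the ergodic decomposition of the Liouville measure and the asymptotic distribution of almost every geodesic.

A properly convex open set $\Omega\subset\RP^n$, $n\geq2$, is \textit{divisible} if a discrete group $\Gamma$ of projective transformations acts cocompactly on it. The Hilbert metric is a $\Gamma$-invariant Finsler metric on $\Omega$, and motion along straight lines defines the geodesic flow on the unit tangent bundle $SM$ of $M=\Gamma\backslash\Omega$. The ellipsoid gives the hyperbolic manifolds. There are many irreducible examples which are not symmetric spaces, and in every dimension $n\geq3$ some of them are not strictly convex (see Benoist \cite{B4} and Blayac and Viaggi \cite{BV}).

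For strictly convex $\Omega$, Benoist \cite{B1} proved that the geodesic flow is Anosov. It therefore has a Sinai--Ruelle--Bowen measure, which was studied by Crampon \cite{Cr}. Unless $\Omega$ is an ellipsoid, the flow preserves no density and the Gauss curvature of $\partial\Omega$ vanishes almost everywhere \cite{B1}. Without strict convexity the flow is neither $C^1$ nor uniformly hyperbolic. In this case Bray \cite{Br} and Blayac \cite{Bl1} constructed a measure of maximal entropy, and Blayac \cite{Bl2} answered a question of Benoist by showing that $\Gamma$ acts minimally on $\partial\Omega$. These results give no information on Lebesgue typical points. To our knowledge it was open whether $\Gamma$ acts ergodically on $\partial\Omega$, whether the segments in $\partial\Omega$ can cover a set of positive measure, and whether the flow has a physical measure. We are not aware of an earlier description of the Liouville measure for $n\geq3$, even in the strictly convex case.

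\bigskip

Section 1 collects what we need about cones, divisible sets and limit sets. We call $x\in\partial\Omega$ \textit{regular} if it lies in only one supporting hyperplane and in no nontrivial segment of $\partial\Omega$. We write $\cN$ for the compact space of pairs consisting of a point of $\partial\Omega$ and a supporting hyperplane at this point.

In Section 2 we consider the curvature measures $\theta_1,\ldots,\theta_n$ of $\Omega$. They live on $\cN$, and $\theta_n$ projects to the surface measure of $\partial\Omega$. Each $\theta_k$ is the trace of a tensor valued measure with a simple projective transformation rule. Pairing two of these gives a flow invariant measure $m_k$, for which the forward and backward endpoints of a geodesic are distributed in the measure classes of $\theta_k$ and $\theta_{n+1-k}$. The \textit{Liouville measure} is the symplectic volume of the cotangent bundle, carried to the unit tangent bundle by the Legendre transform. It is related to the $m_k$ in the following way (Proposition~\ref{P:Liouville}).

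\begin{prop}
For every properly convex open set $\Omega\subset\RP^n$, the Liouville measure is a constant multiple of $m_1+\cdots+m_n$.
\end{prop}

Section 3 proves that the $m_k$ are ergodic, and Section 4 that they are different. Together they yield our main result, which combines Proposition~\ref{P:Regular}, Theorems~\ref{T:Ergodic} and~\ref{T:Singular}, and their corollaries.

\begin{thm}
Let $\Gamma$ divide an irreducible, non-symmetric, properly convex open set $\Omega\subset\RP^n$. Then
\begin{itemize}
\item[(i)] the Liouville measure on $SM$ has exactly $n$ ergodic components, namely $m_1,\ldots,m_n$, and each has full support;
\item[(ii)] for Lebesgue almost every $x\in\partial\Omega$, every geodesic ray ending at $x$ equidistributes in $SM$ with respect to $m_n$;
\item[(iii)] the measures $\theta_1,\ldots,\theta_n$ are $\Gamma$-ergodic and mutually singular; in particular $\Gamma$ acts ergodically on $\partial\Omega$ with the Lebesgue measure;
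\item[(iv)] Lebesgue almost every point of $\partial\Omega$ is regular, and the second fundamental form of $\partial\Omega$ vanishes almost everywhere;
\item[(v)] $\Gamma$ acts minimally on $\cN$.
\end{itemize}
\end{thm}

Thus the Liouville measure is never ergodic for these manifolds. Parts (iv) and (v) strengthen the theorem of \cite{Bl2}, which we do not use.

Several ideas in the proof are classical. The passage from boundary measures to flow invariant measures is Sullivan's \cite{Su}, and ergodicity is obtained by Hopf's argument \cite{Ho}. The use of recurrence to rule out flat behaviour follows Knieper \cite{Kn} and Blayac \cite{Bl1}. Pozzetti, Sambarino and Wienhard \cite{PSW} used the Lebesgue measure of a Lipschitz limit set as a Patterson--Sullivan measure. The scalar curvature measures of cones are treated in Schneider's book \cite{Sch}.

\section{Background}

We fix $d=n+1\geq3$ and $V=\R^d$, which we identify with its dual by the standard inner product. For an invertible linear map $g$ we put $g^*=(g^T)^{-1}$, so that $\ip{g^*\xi}{gv}=\ip{\xi}{v}$.

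Let $C\subset V$ be an open convex cone over $\Omega$ and $K$ its closure. Let $K^*=\{\xi\mid\ip{\xi}{v}\geq0\text{ for all }v\in K\}$, with interior $C^*$. We write $w\leq p$ if $p-w\in K$, and we order covectors by $K^*$. If $p$ stays in a compact subset of $C$, then $\ip{\xi}{p}\geq c|\xi|$ for all $\xi\in K^*$, with $c>0$. Projective automorphisms of $\Omega$ are represented by matrices of determinant $\pm1$ that preserve $C$. They act on
\[
\cN=\{(v,\xi)\in K\times K^*\mid |v|=|\xi|=1,\ \ip{\xi}{v}=0\}
\]
by $g(v,\xi)=(gv/|gv|,\,g^*\xi/|g^*\xi|)$. We say that $\omega=(v,\xi)$ lies over $[v]\in\partial\Omega$.

A point of $\partial\Omega$ is \textit{smooth} if it has only one supporting hyperplane. It is regular if, in addition, this hyperplane contains no other point of $\overline\Omega$.

\subsection{The geodesic flow}
We identify the unit tangent bundle of the Hilbert metric with
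\[
S\Omega=\{(v,v')\in\partial C\times\partial C\mid v+v'\in C\}/\R_{>0}.
\]
The vector $(v,v')$ is based at $[v+v']$. Its forward endpoint is $[v]$ and its backward endpoint is $[v']$. The geodesic flow is $\varphi_t(v,v')=(e^tv,e^{-t}v')$. If $\Gamma$ divides $\Omega$, then $SM=\Gamma\backslash S\Omega$ is a compact metrizable space. We allow $\Gamma$ to have torsion. The following fact is well known.

\begin{lemma}\label{L:Asymptotic}
Let $\Gamma$ divide $\Omega$, and let $u_1,u_2\in S\Omega$ have the same smooth forward endpoint. Then there is $\tau\in\R$ such that $f(\varphi_tu_1)-f(\varphi_{t+\tau}u_2)\to0$ as $t\to+\infty$, for every continuous function $f$ on $SM$.
\end{lemma}
\begin{proof}
Write $u_i=(v,v_i)$ and let $\xi$ support $C$ at $v$. After moving $u_2$ along its orbit we have $\ip{\xi}{v_1}=\ip{\xi}{v_2}>0$. Since $[v]$ is smooth, every $b$ with $\ip{\xi}{b}>0$ satisfies $v+sb\in C$ for small $s>0$. Taking $b=(1+\varepsilon)v_1-v_2$ gives $v+sv_2\leq(1+\varepsilon)(v+sv_1)$ for small $s$. The same holds with $v_1$ and $v_2$ exchanged. So the Hilbert distance between the base points of $\varphi_tu_1$ and $\varphi_tu_2$ tends to $0$. A unit vector is determined by its base points at times $0$ and $1$, and the lemma follows from the compactness of $SM$.
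\end{proof}

\subsection{Divisible convex sets}
The set $\Omega$ is \textit{irreducible} if $C$ is not a direct sum of two cones of smaller dimension. It is \textit{symmetric} if each of its points is the isolated fixed point of a projective involution of $\Omega$. We rely on two structure theorems.

\begin{theorem}\label{T:Input}
Let $\Gamma$ divide an irreducible non-symmetric $\Omega$.
\begin{itemize}
\item[(a)] {\rm(Benoist \cite{B2})} The Zariski closure of $\Gamma$ contains $\SL(V)$.
\item[(b)] {\rm(Zimmer \cite{Zi}, Islam \cite{Is})} $\partial\Omega$ contains a regular point.
\end{itemize}
\end{theorem}

Part (b) is a form of Zimmer's rank rigidity theorem: $\Gamma$ contains a rank one element in the sense of Islam, and the attracting fixed point of such an element is regular. Except in Section 2, we assume from now on that $\Gamma$ and $\Omega$ are as in Theorem~\ref{T:Input}.

\begin{lemma}\label{L:Closed}
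A nonempty closed $\Gamma$-invariant set $Y\subset\cN$ contains every pair that lies over a regular point.
\end{lemma}
\begin{proof}
Let $x$ be regular. By cocompactness there are $\gamma_j\in\Gamma$ and $p_j\to p$ in $C$ with $[\gamma_jp_j]\to x$. We may assume that $\gamma_j/\|\gamma_j\|$ converges to some $A\neq0$. Every $w\in K$ satisfies $0\leq w\leq cp$ for some $c$, and hence $0\leq Aw\leq cAp$. Thus $Ap\neq0$ and $[Ap]=x$. As $x$ is an extreme point, the image of $A$ is the line $x$.

By Theorem~\ref{T:Input}(a) there is $(v,\xi)\in Y$ with $Av\neq0$. Then $[\gamma_jv]\to x$. So $Y$ contains a pair over $x$, and there is only one such pair.
\end{proof}

\subsection{Flags and quadratic tensors}
For a $k$-dimensional subspace $E\subset V$, let $E^2$ denote the orthogonal projection of $\bigwedge^kV$ onto the line $\bigwedge^kE$. Let $\cQ_k$ be the linear span of the operators $E^2$. Since the trace form is positive definite on symmetric operators,
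\begin{equation}\label{E:Separate}
\text{if $N\in\cQ_k$ and $\tr(E^2N)=0$ for all $E$, then $N=0$.}
\end{equation}
An invertible map $g$ acts on $\cQ_k$ by $g\cdot N=(\bigwedge^kg)N(\bigwedge^kg)^T$. After normalization it also acts on the compact set $\cP_k$ of positive semidefinite elements of $\cQ_k$ of trace one.

The wedge product induces a bilinear pairing of $\cQ_k$ with $\cQ_{d-k}$ such that
\[
[E^2,E'^2]=(e\wedge e')^2
\]
for unit vectors $e\in\bigwedge^kE$ and $e'\in\bigwedge^{d-k}E'$. It is invariant under matrices of determinant $\pm1$ and nonnegative on $\cP_k\times\cP_{d-k}$. We have $[N,(E^\perp)^2]=\tr(E^2N)$, so the pairing is nondegenerate by \eqref{E:Separate}.

Let $\cF$ be the variety of complete flags $F=(F_1\subset\cdots\subset F_{d-1})$ in $V$. A matrix is \textit{loxodromic} if its eigenvalues have distinct absolute values. The \textit{limit set} $\Lim\subset\cF$ is the closure of the set of attracting flags of the loxodromic elements of $\Gamma$. Zariski density has the following consequence.

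\begin{theorem}[\cite{B0}]\label{T:Limit}
The set $\Lim$ is nonempty and $\Gamma$ acts minimally on it. Every nonempty relatively open subset of $\Lim$ is Zariski dense in $\cF$.
\end{theorem}

\begin{lemma}\label{L:Support}
Let $J\subset\{1,\ldots,n\}$ and let $Y\subset\cN\times\prod_{k\in J}\cP_k$ be nonempty, closed and $\Gamma$-invariant. For every $F\in\Lim$, the set $Y$ contains a point $(v,\xi,(F_k^2)_{k\in J})$ with $\R v=F_1$ and $\xi^\perp=F_{d-1}$.
\end{lemma}
\begin{proof}
Since $Y$ is compact, we may assume that $F$ is the attracting flag of a loxodromic element $h\in\Gamma$. Let $F^-$ be its repelling flag and take $y=(v,\xi,(N_k))\in Y$. Each of the conditions
\[
gv\notin F^-_{d-1},\qquad g^*\xi\not\perp F_1^-,\qquad [g\cdot N_k,(F^-_{d-k})^2]\neq0
\]
defines a nonempty Zariski open set of $g\in\SL(V)$. For the last one this follows from \eqref{E:Separate}. So some $g\in\Gamma$ satisfies all of them, and then $h^jgy$ converges to a point of the required form.
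\end{proof}

In particular $F\mapsto(F_1,F_{d-1})$ defines an equivariant map $\pi:\Lim\to\cN$.

\section{Curvature measures and the Liouville measure}

In this section $\Omega$ is an arbitrary properly convex open set.

\subsection{Tensor valued curvature measures}
Let $P$ be a symmetric matrix with orthonormal eigenvectors $e_i$ and eigenvalues $p_i\in[0,1]$. For $I\subset\{1,\ldots,d\}$ let $E_I$ be the span of the $e_i$ with $i\in I$. We put
\[
M_k(P)=\sum_{|I|=k}\ \prod_{i\in I}p_i\prod_{i\notin I}(1-p_i)\,E_I^2\ \in\cQ_k .
\]
Expanding a determinant column by column in the basis $(e_i)$ gives, for every symmetric $S$,
\begin{equation}\label{E:Det}
\det\bigl(sSP+t(1-P)\bigr)=\sum_{k=0}^d s^kt^{d-k}\tr\bigl({\textstyle\bigwedge^k}S\;M_k(P)\bigr).
\end{equation}
If $S$ is the orthogonal projection onto a $k$-dimensional space $E$, then $\bigwedge^kS=E^2$. So by \eqref{E:Separate} the identity \eqref{E:Det} determines $M_k(P)$, which is therefore a polynomial in $P$. For a second matrix $P'$ of the same kind,
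\begin{equation}\label{E:Det2}
\det\bigl((1-P')P+P'(1-P)\bigr)=\sum_{k=0}^d\,[M_k(P),M_{d-k}(P')].
\end{equation}
For invertible $P'$ this is \eqref{E:Det} with $S=P'^{-1}(1-P')$ and $s=t=1$, multiplied by $\det P'$. The general case follows by continuity.

Let $\Pi:V\to K$ be the nearest point projection. By Moreau's theorem \cite{Mo}, every $z\in V$ can be written uniquely as
\[
z=v-\xi,\qquad v\in K,\quad\xi\in K^*,\quad\ip{\xi}{v}=0,
\]
and then $v=\Pi(z)$. Hence $((v,\xi),a,b)\mapsto av-b\xi$ is a homeomorphism from $\cN\times\R_{>0}^2$ onto the open set $W=V\setminus(K\cup-K^*)$.

The map $\Pi$ is $1$-Lipschitz and is the gradient of the convex function $|\Pi|^2/2$. So its derivative $P(z)$ exists almost everywhere and is symmetric with eigenvalues in $[0,1]$. We write $M_k(z)=M_k(P(z))$. For $z=v-\xi\in W$ we have $P(z)v=v$ and $P(z)\xi=0$. Thus $M_0$ and $M_d$ vanish on $W$, and $\sum_{k=1}^n\tr M_k=1$ there.

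\begin{lemma}\label{L:Transform}
Let $g$ preserve $C$, with $\det g=\pm1$, and let $s,t>0$. The map $T:v-\xi\mapsto sgv-tg^*\xi$ is a bi-Lipschitz homeomorphism of $W$, and almost everywhere
\[
M_k(Tz)\,|\det DT(z)|=s^kt^{d-k}\,g\cdot M_k(z).
\]
\end{lemma}
\begin{proof}
The map $T$ is Lipschitz and its inverse has the same form. Put $P=P(z)$, $\tilde P=P(Tz)$ and $D=DT(z)$. The chain rule gives $\tilde PD=sgP$ and $(1-\tilde P)D=tg^*(1-P)$. Therefore, for symmetric $S$ and real $r$,
\[
\det(rS\tilde P+1-\tilde P)\det D=\det g^*\,\det\bigl(rs\,g^TSg\,P+t(1-P)\bigr).
\]
Taking $S=1$ and $r=1$ shows that $\det D$ has the sign of $\det g^*=\pm1$. We now expand both sides by \eqref{E:Det}, compare the coefficients of $r^k$ and apply \eqref{E:Separate}.
\end{proof}

By the case $g=1$, the measure $a^{-k}b^{k-d}M_k(z)\,dz$ on $\cN\times\R_{>0}^2$ is invariant under $\R_{>0}^2$. So for $1\leq k\leq n$ there are a finite measure $\theta_k$ on $\cN$ and a Borel map $N_k:\cN\to\cP_k$ such that
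\begin{equation}\label{E:Polar}
M_k(z)\,dz=N_k(\omega)\,d\theta_k(\omega)\;a^kb^{d-k}\,\frac{da}{a}\frac{db}{b}.
\end{equation}
We call $\theta_1,\ldots,\theta_n$ the \textit{curvature measures} of $\Omega$. Up to constants they are the support measures of the cone $K$ (see \cite{Sch}), although we will not need this. Lemma~\ref{L:Transform} now says that, for Borel sets $U\subset\cN$,
\begin{equation}\label{E:Conformal}
\int_{gU}N_k\,d\theta_k=\int_U\frac{g\cdot N_k(v,\xi)}{|gv|^k\,|g^*\xi|^{d-k}}\,d\theta_k(v,\xi).
\end{equation}
Thus $\theta_k$ is quasi-invariant and $N_k$ is equivariant almost everywhere.

\begin{lemma}\label{L:Basic}
Each $\theta_k$ is nonzero, and $\theta_1+\cdots+\theta_n$ has full support in $\cN$. The projection of $\theta_n$ to $\partial\Omega$ is the surface measure for the spherical metric.
\end{lemma}
\begin{proof}
Choose a $k$-dimensional subspace $E$ that meets $C^*$, and let $S$ be the orthogonal projection onto $E$. Consider the Lipschitz map
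\[
\Psi(v-\xi)=Sv-(1-S)\xi .
\]
By \eqref{E:Det2} with $P'=1-S$, its Jacobian is $\tr(E^2M_k)\leq\tr M_k$. Let $a\in S(C)$ and $0\neq c\in E^\perp$. The set $\{v\in K\mid Sv=a\}$ is compact, meets $C$ and does not contain $0$. Let $v$ minimize $\ip{c}{\cdot}$ on it. By the Lagrange multiplier rule there is $\xi\in K^*\cap(c+E)$ with $\ip{\xi}{v}=0$. Then $v-\xi\in W$ and $\Psi(v-\xi)=a-c$. So $\Psi(W)$ has positive measure, and $\theta_k\neq0$.

The assertion on the support follows from $\sum\tr M_k=1$.

Since $P(z)$ has the eigenvalue $0$, the number $\tr M_n(z)$ is the product of its other eigenvalues. This is the $n$-dimensional Jacobian of $\Pi:W\to\partial C$. Almost every point of $\partial C$ is smooth, and the fibre of $\Pi$ over a smooth point is a ray. So the coarea formula \cite[3.2.22]{Fe}, applied to the region $a,b\leq1$, gives the last assertion.
\end{proof}

\subsection{The decomposition of the Liouville measure}
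Let $\cN^{(2)}$ be the set of pairs $\omega=(v,\xi)$, $\omega'=(v',\xi')$ in $\cN$ with $v+v'\in C$. On this set $\ip{\xi}{v'}$ and $\ip{\xi'}{v}$ are positive, and we define
\begin{equation}\label{E:Current}
d\lambda_k(\omega,\omega')=\frac{[N_k(\omega),N_{d-k}(\omega')]}{\ip{\xi}{v'}^{d-k}\ip{\xi'}{v}^{k}}\;d\theta_k(\omega)\,d\theta_{d-k}(\omega').
\end{equation}
Under an automorphism $g$, the four norm factors produced by \eqref{E:Conformal} cancel against those produced by the denominator. So $\lambda_k$ is invariant.

Let $m_k$ be the image of $\lambda_k\otimes dt$ under $(\omega,\omega',t)\mapsto(e^tv,e^{-t}v')\in S\Omega$. It is invariant under the flow and under the automorphisms of $\Omega$. It is locally finite, because $\ip{\xi}{v'}$ and $\ip{\xi'}{v}$ are bounded below for the geodesics that meet a given compact set. Reversing the direction of vectors exchanges $m_k$ and $m_{d-k}$.

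Next we write down the Liouville measure. For $p\in C$ and $\eta\in V$ put
\[
h(p,\eta)=\max\{\ip{\eta}{w}\mid 0\leq w\leq p\}.
\]
The cotangent space at $[p]$ is $p^\perp$, and the dual of the Hilbert norm on it is $2h(p,\cdot)$. If $\eta\notin K^*\cup-K^*$, then a maximizer $v$ defines a unit vector $\ell(p,\eta)=(v,p-v)\in S\Omega$. For $\eta\in p^\perp$ this is the Legendre transform of $\eta$, that is, the unit vector on which $\eta$ attains its norm. It is unique for almost every $\eta\in p^\perp$, since a norm is differentiable almost everywhere. The Liouville measure is the image under $\ell$ of the symplectic volume of the disc bundle $\{h\leq1\}$. In homogeneous coordinates, for $f$ continuous with compact support,
\[
\Liou(f)=\int_{p\in C,\ 1\leq|p|\leq e}\ \int_{\eta\in p^\perp,\ h(p,\eta)\leq1}f(\ell(p,\eta))\,d\eta\,\frac{dp}{|p|}.
\]
Its projection to $\Omega$ is a multiple of the Holmes--Thompson volume.

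\begin{proposition}\label{P:Liouville}
We have $\Liou=\frac2n\,(m_1+\cdots+m_n)$.
\end{proposition}
\begin{proof}
On the open set of all $(z,z')=(v-\xi,v'-\xi')\in W\times W$ with $v+v'\in C$, consider the Lipschitz map
\[
\Phi(z,z')=(p,\eta)=(v+v',\,\xi'-\xi).
\]
Put $A=\ip{\xi}{v'}>0$ and $B=\ip{\xi'}{v}>0$. Then $\ip{\eta}{v}=B$ and $\ip{\eta}{v'}=-A$, so $\eta\notin K^*\cup-K^*$. If $0\leq w\leq q$, then $\ip{\eta}{w}\leq\ip{\xi'}{q}$, with equality for $w=v$ and $q=p$. Hence
\[
h(p,\eta)=B,\qquad\ip{\eta}{p}=B-A.
\]
Moreover, $v$ is a subgradient of the convex function $h(p,\cdot)$ at $\eta$, and $\xi'$ is a supergradient of the concave function $h(\cdot,\eta)$ at $p$. It follows that almost every $(p,\eta)$ has at most one preimage.

Conversely, let $p\in C$ and $\eta\notin K^*\cup-K^*$. A maximizer $v$, together with the Lagrange multipliers $\xi$ and $\xi'$ of the constraints $0\leq w$ and $w\leq p$, gives a preimage of $(p,\eta)$.

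With $P=P(z)$ and $P'=P(z')$, the Jacobian of $\Phi$ is
\[
\left|\det\begin{pmatrix}P&P'\\1-P&-(1-P')\end{pmatrix}\right|=\bigl|\det\bigl((1-P')P+P'(1-P)\bigr)\bigr|,
\]
because the two blocks on the right commute. By \eqref{E:Det2} and the area formula, $dp\,d\eta$ corresponds to $\sum_k[M_k(z),M_{d-k}(z')]\,dz\,dz'$. We insert \eqref{E:Polar} for $z$ and $z'$, and use $A,B$ as variables in place of $b,b'$. This gives
\[
\sum_{k=1}^n d\lambda_k\;A^{d-k}B^k\,\frac{dA}{A}\frac{dB}{B}\frac{da}{a}\frac{da'}{a'}.
\]
If $t=\frac12\log(a/a')$ and $r=|p|$, then $\frac{da}{a}\frac{da'}{a'}=2\,dt\,\frac{dr}{r}$.

Now integrate $f\circ\ell$ over the part of the image of $\Phi$ where $1\leq|p|\leq e$, $h(p,\eta)\leq1$ and $0\leq\ip{\eta}{p}\leq\varepsilon$. The result is
\[
2\sum_{k=1}^n m_k(f)\iint_{0<A\leq B\leq1,\ B-A\leq\varepsilon}A^{d-k-1}B^{k-1}\,dA\,dB .
\]
After division by $\varepsilon$, this tends to $\frac2n\sum_km_k(f)$ as $\varepsilon\to0$. On the other hand, $\ell(p,\cdot)$ is continuous at every point where the maximizer is unique, hence at almost every point of $p^\perp$. So by dominated convergence the same limit equals $\Liou(f)$.
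\end{proof}

\section{Ergodicity}

We return to a divisible set as in Theorem~\ref{T:Input}. Since $SM$ is compact, each $m_k$ descends to a \textit{finite} invariant measure on $SM$, for which we keep the same name. The density in \eqref{E:Current} may have zeros. The next lemma shows that it is positive often enough.

\begin{lemma}\label{L:Positive}
Let $U\subset\cN$ be an open set that meets $\pi(\Lim)$, and let $R_1,R_2\in\cP_k$. Then the set of $\omega'\in U$ with $[R_i,N_{d-k}(\omega')]>0$ for $i=1,2$ has positive $\theta_{d-k}$-measure.
\end{lemma}
\begin{proof}
By \eqref{E:Separate} and Theorem~\ref{T:Limit}, there is $F\in\Lim$ with $\pi(F)\in U$ and $[R_i,F_{d-k}^2]>0$ for $i=1,2$. Consider the image of $\theta_{d-k}$ under $\omega'\mapsto(\omega',N_{d-k}(\omega'))$. Its support is nonempty by Lemma~\ref{L:Basic} and $\Gamma$-invariant by \eqref{E:Conformal}. By Lemma~\ref{L:Support} it contains $(\pi(F),F_{d-k}^2)$. The conditions in the statement define an open neighbourhood of this point.
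\end{proof}

\subsection{Almost every boundary point is regular}
We say that two points $x,x'\in\partial\Omega$ are \textit{separated} if no supporting hyperplane at $x$ meets a supporting hyperplane at $x'$ inside $\overline\Omega$. By compactness this is an open condition. It implies that the open segment between $x$ and $x'$ lies in $\Omega$. A regular point is separated from every other point of $\partial\Omega$.

\begin{lemma}\label{L:Recurrent}
Let $u\in S\Omega$ have separated endpoints, and suppose that its image in $SM$ is forward recurrent. Then the forward endpoint of $u$ is regular.
\end{lemma}
\begin{proof}
Write $u=(v,v')$ and consider the nonempty compact sets
\begin{align*}
X&=\{\xi\in K^*\mid\ip{\xi}{v}=0,\ \ip{\xi}{v'}=1\},\\
X'&=\{\xi\in K^*\mid\ip{\xi}{v}=1,\ \ip{\xi}{v'}=0\}.
\end{align*}
As the endpoints are separated, $X+X'$ has a compact neighbourhood $Z$ in $C^*$. Choose $L>1$ such that $\tilde\zeta\leq L\zeta$ for all $\zeta,\tilde\zeta\in Z$.

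By recurrence there are positive multiples $g_j$ of elements of $\Gamma$, and numbers $\varepsilon_j=e^{-2t_j}\to0$, such that
\[
v_j:=\varepsilon_j^{-1}g_jv\to v,\qquad v_j':=g_jv'\to v'.
\]
Let $\xi\in X$, and let $\eta\in K^*$ satisfy $\ip{\eta}{v}=1$. On the vectors $v_j$ and $v_j'$, the covector $g_j^*\xi$ takes the values $0$ and $1$, and $\varepsilon_jg_j^*\eta$ takes the values $1$ and $\varepsilon_j\ip{\eta}{v'}$. Since $v_j+v_j'$ converges in $C$, both sequences of covectors are bounded. They accumulate only in $X$ and $X'$ respectively. Hence $g_j^*(\xi+\varepsilon_j\eta)\in Z$ for large $j$. If $\tilde\xi,\tilde\eta$ is a second such pair, we conclude that
\begin{equation}\label{E:Compare}
\tilde\xi+\varepsilon_j\tilde\eta\leq L(\xi+\varepsilon_j\eta)\qquad\text{for all large }j.
\end{equation}
The constant $L$ does not depend on the two pairs.

Letting $j\to\infty$ gives $\tilde\xi\leq L\xi$, so that $(L\xi-\tilde\xi)/(L-1)\in X$. If $\xi$ and $\tilde\xi$ realize the diameter of $X$, this forces $\xi=\tilde\xi$. Thus $X=\{\xi\}$ and $[v]$ is smooth.

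Now let $w\in K$ with $\ip{\xi}{w}=0$. Let $a\geq0$ be maximal with $w_0=w-av\in K$. Evaluating \eqref{E:Compare} on $w_0$ gives $\ip{\tilde\eta}{w_0}\leq L\ip{\eta}{w_0}$. For every $\delta>0$ we have $w_0-\delta v\notin K$, so we can choose $\eta$ with $\ip{\eta}{w_0}<\delta$. Taking $\tilde\eta\in C^*$, we obtain $w_0=0$. So the supporting hyperplane meets $\overline\Omega$ only in $[v]$.
\end{proof}

\begin{proposition}\label{P:Regular}
For every $k$, $\theta_k$-almost every pair lies over a regular point.
\end{proposition}
\begin{proof}
Let $x_0$ be a regular point, which exists by Theorem~\ref{T:Input}(b). By Lemma~\ref{L:Closed}, the pair $\omega_0$ over $x_0$ belongs to $\pi(\Lim)$.

By the Poincar\'e recurrence theorem, $\lambda_k$-almost every $(\omega,\omega')$ defines a forward recurrent geodesic. By Fubini's theorem, $\theta_k$-almost every $\omega$ therefore has the following property: the geodesic is recurrent for $\theta_{d-k}$-almost every $\omega'$ such that $(\omega,\omega')\in\cN^{(2)}$ and $[N_k(\omega),N_{d-k}(\omega')]>0$.

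Let $\omega$ have this property and lie over $x\neq x_0$. The pairs lying over points separated from $x$ form an open neighbourhood $U$ of $\omega_0$. By Lemma~\ref{L:Positive}, some $\omega'\in U$ gives a recurrent geodesic. So $x$ is regular by Lemma~\ref{L:Recurrent}.
\end{proof}

In particular the projection $\cN\to\partial\Omega$ is injective on a set of full measure for all $\theta_k$, and we may regard the $\theta_k$ as measures on $\partial\Omega$.

\begin{corollary}\label{C:Minimal}
The action of $\Gamma$ on $\cN$ is minimal. Every $m_k$ has full support. The two marginals of $\lambda_k$ have the same null sets as $\theta_k$ and $\theta_{d-k}$.
\end{corollary}
\begin{proof}
By Lemma~\ref{L:Basic} and Proposition~\ref{P:Regular}, the pairs over regular points are dense in $\cN$. So minimality follows from Lemma~\ref{L:Closed}. Consequently $\pi(\Lim)=\cN$ and each $\theta_k$ has full support. Lemma~\ref{L:Positive} now applies to every nonempty open set, and the remaining assertions follow from \eqref{E:Current}.
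\end{proof}

\subsection{The Hopf argument}
Let $\overline m_k$ be the probability measure on $SM$ that is proportional to $m_k$.

\begin{theorem}\label{T:Ergodic}
Let $1\leq k\leq n$. For $\theta_k$-almost every $x\in\partial\Omega$, every $u\in S\Omega$ with forward endpoint $x$, and every continuous function $f$ on $SM$,
\[
\lim_{T\to\infty}\frac1T\int_0^Tf(\varphi_tu)\,dt=\int f\,d\overline m_k .
\]
The measure $m_k$ is ergodic for the geodesic flow, and $\theta_k$ is ergodic for $\Gamma$.
\end{theorem}
\begin{proof}
Fix $f$. By Birkhoff's theorem, the forward and backward time averages of $f$ exist and agree $m_k$-almost everywhere. If the forward endpoint of a vector is smooth, then by Lemma~\ref{L:Asymptotic} the existence and the value of the forward average depend only on this endpoint. The same is true for the backward average. By Proposition~\ref{P:Regular} we thus obtain measurable functions $f^+$ and $f^-$ on $\cN$ with
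\[
f^+(\omega)=f^-(\omega')\qquad\text{for $\lambda_k$-almost all }(\omega,\omega').
\]
By Fubini's theorem, there is a $\theta_k$-conull set of pairs $\omega$ over regular points for which this equality holds for $\theta_{d-k}$-almost every $\omega'\neq\omega$ with $[N_k(\omega),N_{d-k}(\omega')]>0$.

Let $\omega_1$ and $\omega_2$ belong to this set. Lemma~\ref{L:Positive}, with $U=\cN\setminus\{\omega_1,\omega_2\}$ and $R_i=N_k(\omega_i)$, provides an $\omega'$ with $f^+(\omega_1)=f^-(\omega')=f^+(\omega_2)$. So $f^+$ is constant almost everywhere, and the constant must be $\int f\,d\overline m_k$. Letting $f$ run through a countable dense set proves the first assertion and the ergodicity of $m_k$.

If $U\subset\partial\Omega$ is a $\Gamma$-invariant Borel set, then the vectors with forward endpoint in $U$ form a flow invariant subset of $SM$. This subset is null or conull. By Corollary~\ref{C:Minimal}, $U$ is null or conull for $\theta_k$.
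\end{proof}

\begin{corollary}\label{C:Physical}
The group $\Gamma$ acts ergodically on $\partial\Omega$ with the Lebesgue measure, and almost every point of $\partial\Omega$ is regular. The forward orbit of Lebesgue almost every vector in $SM$ equidistributes with respect to $\overline m_n$.
\end{corollary}
\begin{proof}
By Lemma~\ref{L:Basic} this is the case $k=n$ of Proposition~\ref{P:Regular} and Theorem~\ref{T:Ergodic}. For the last assertion, note that the radial projection from the sphere of directions at a point of $\Omega$ onto $\partial\Omega$ is bi-Lipschitz.
\end{proof}

\section{Singularity of the curvature measures}

It remains to show that no two of the ergodic measures $\overline m_k$ coincide. A coincidence would give a polynomial identity on the limit set, which Zariski density forbids.

\begin{theorem}\label{T:Singular}
The measures $\theta_1,\ldots,\theta_n$ are mutually singular, and so are $m_1,\ldots,m_n$. Hence the Liouville measure on $SM$ has exactly $n$ ergodic components.
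\end{theorem}
\begin{proof}
By Corollary~\ref{C:Minimal}, Theorem~\ref{T:Ergodic} and Proposition~\ref{P:Liouville}, it suffices to prove the first assertion.

Suppose that $\theta_k$ and $\theta_l$ are not mutually singular, where $k<l$. Both are quasi-invariant and ergodic, so they are equivalent. By Theorem~\ref{T:Ergodic}, some ray equidistributes with respect to both $\overline m_k$ and $\overline m_l$. Hence $\overline m_k=\overline m_l$, and $\lambda_k$ is proportional to $\lambda_l$. By Corollary~\ref{C:Minimal}, $\theta_{d-k}$ and $\theta_{d-l}$ are equivalent as well.

Put $y=(v,\xi,N_k,N_l)$ and $y'=(v',\xi',N'_{d-k},N'_{d-l})$, and define
\begin{align*}
G(y,y')&=[N_k,N'_{d-k}]\,\ip{\xi'}{v}^{l-k},\\
H(y,y')&=[N_l,N'_{d-l}]\,\ip{\xi}{v'}^{l-k}.
\end{align*}
We regard $y$ as a function of $\omega$ and $y'$ as a function of $\omega'$. Comparing the densities in \eqref{E:Current} gives positive functions $\alpha,\beta$ with $G=\alpha(\omega)\beta(\omega')H$ almost everywhere on $\cN^{(2)}$. By Proposition~\ref{P:Regular}, almost every pair outside $\cN^{(2)}$ has $\omega=\omega'$, and then $G=H=0$. So the relation holds $\theta_k\otimes\theta_{d-k}$-almost everywhere. Writing $G_{ij}=G(y_i,y_j')$ and $H_{ij}=H(y_i,y_j')$, we get
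\begin{equation}\label{E:Identity}
G_{11}G_{22}H_{12}H_{21}=G_{12}G_{21}H_{11}H_{22}
\end{equation}
for almost all $y_1,y_2,y_1',y_2'$.

By continuity, \eqref{E:Identity} holds whenever the four points lie in the supports of the distributions of $y$ and $y'$. These supports are nonempty, closed and $\Gamma$-invariant. So by Lemma~\ref{L:Support} the identity holds for the points defined by any four flags $F^1,F^2,F'^1,F'^2$ in $\Lim$. It is homogeneous in each of its arguments, so it is a Zariski closed condition on the four flags. By Theorem~\ref{T:Limit} it holds on all of $\cF^4$.

For flags $F$ and $F'$, let $\Delta_j(F,F')$ be the wedge product of unit Pl\"ucker vectors of $F_j$ and $F'_{d-j}$. Up to sign,
\[
G=\Delta_k^2\,\Delta_1^{l-k},\qquad H=\Delta_l^2\,\Delta_{d-1}^{l-k}.
\]
Let $F^1$ be the flag of an ordered basis $(e_1,\ldots,e_d)$. Let $F'^1$ be the flag of $(e_d,\ldots,e_1)$ with $e_k$ and $e_{k+1}$ exchanged. Then $\Delta_j(F^1,F'^1)$ vanishes exactly for $j=k$. Choose $F^2$ and $F'^2$ in general position. Since $k<l\leq d-1$, we have $G_{11}=0$, while the right-hand side of \eqref{E:Identity} is nonzero. This is a contradiction.
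\end{proof}

\begin{corollary}\label{C:Flat}
At Lebesgue almost every point, $\partial\Omega$ is the graph over its tangent hyperplane of a function $f$ with $f(w)=o(|w|^2)$.
\end{corollary}
\begin{proof}
By Theorem~\ref{T:Singular} and \eqref{E:Polar}, for almost every $z\in W$ only one of the numbers $\tr M_k(z)$ is nonzero. So the polynomial $\sum_ks^k\tr M_k(z)=\prod_i(sp_i+1-p_i)$ is a monomial, and $P(z)$ is an orthogonal projection. Hence for $\theta_n$-almost every $x$, the point $x$ is smooth and there is $z=v-\xi\in W$ with $[v]=x$ such that $P(z)$ is the projection onto $\xi^\perp$.

For small $w\in\xi^\perp$, let $z+w=v_w-\xi_w$ be the Moreau decomposition. Then $v_w=v+w+o(|w|)$ and $\xi_w=\xi+o(|w|)$. Therefore
\[
0\leq\ip{\xi}{v_w}=\ip{\xi-\xi_w}{v_w-v}-\ip{\xi_w}{v}\leq o(|w|^2).
\]
So the nonnegative convex function $f$ whose graph over $v+\xi^\perp$ is $\partial C$ satisfies $f(w+o(|w|))=o(|w|^2)$. Apply this to the vertices $w$ of a cube of side $\delta$ centred at $0$. The convex hull of the perturbed vertices contains a ball of radius $\delta/4$ when $\delta$ is small. By convexity $f=o(\delta^2)$ on this ball. Restricting to an affine chart gives the claim for $\partial\Omega$.
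\end{proof}

The last corollary extends a result of Benoist \cite{B1} to sets that are not strictly convex.

\begin{corollary}
The geodesic flow on $SM$ preserves no probability measure that is absolutely continuous with respect to the Lebesgue measure.
\end{corollary}
\begin{proof}
By Corollary~\ref{C:Physical} and Birkhoff's theorem, such a measure would equal $\overline m_n$. By reversing time, it would also equal $\overline m_1$. As $n\geq2$, this contradicts Theorem~\ref{T:Singular}.
\end{proof}

\begin{rem}
For the ellipsoid all $\theta_k$ belong to the Lebesgue class, and all $m_k$ are multiples of the usual Liouville measure, which is ergodic \cite{Ho}. So among the irreducible divisible sets that are not symmetric spaces of higher rank, ergodicity of the Liouville measure characterizes hyperbolic space.
\end{rem}

\begin{thebibliography}{99}

\bibitem{B0} Y. Benoist,
\emph{Propri\'et\'es asymptotiques des groupes lin\'eaires},
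Geom. Funct. Anal. \textbf{7} (1997), 1--47.

\bibitem{B1} Y. Benoist,
\emph{Convexes divisibles I},
in: Algebraic groups and arithmetic, Tata Inst. Fund. Res., Mumbai, 2004, 339--374.

\bibitem{B2} Y. Benoist,
\emph{Convexes divisibles II},
Duke Math. J. \textbf{120} (2003), 97--120.

\bibitem{B4} Y. Benoist,
\emph{Convexes divisibles IV. Structure du bord en dimension 3},
Invent. Math. \textbf{164} (2006), 249--278.

\bibitem{Bl1} P.-L. Blayac,
\emph{Patterson--Sullivan densities in convex projective geometry},
arXiv preprint, 2021.

\bibitem{Bl2} P.-L. Blayac,
\emph{The boundary of rank-one divisible convex sets},
Bull. Soc. Math. France \textbf{152} (2024).

\bibitem{BV} P.-L. Blayac and G. Viaggi,
\emph{Divisible convex sets with properly embedded cones},
arXiv preprint, 2023.

\bibitem{Br} H. Bray,
\emph{Ergodicity of Bowen--Margulis measure for the Benoist 3-manifolds},
J. Mod. Dyn. \textbf{16} (2020), 305--329.

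\bibitem{Cr} M. Crampon,
\emph{Lyapunov exponents in Hilbert geometry},
Ergodic Theory Dynam. Systems \textbf{34} (2014), 501--533.

\bibitem{Fe} H. Federer,
\emph{Geometric measure theory},
Springer-Verlag, New York, 1969.

\bibitem{Ho} E. Hopf,
\emph{Statistik der geod\"atischen Linien in Mannigfaltigkeiten negativer Kr\"ummung},
Ber. Verh. S\"achs. Akad. Wiss. Leipzig \textbf{91} (1939), 261--304.

\bibitem{Is} M. Islam,
\emph{Rank-one Hilbert geometries},
Geom. Topol. \textbf{29} (2025).

\bibitem{Kn} G. Knieper,
\emph{The uniqueness of the measure of maximal entropy for geodesic flows on rank 1 manifolds},
Ann. of Math. (2) \textbf{148} (1998), 291--314.

\bibitem{Mo} J.-J. Moreau,
\emph{D\'ecomposition orthogonale d'un espace hilbertien selon deux c\^ones mutuellement polaires},
C. R. Acad. Sci. Paris \textbf{255} (1962), 238--240.

\bibitem{PSW} M. B. Pozzetti, A. Sambarino and A. Wienhard,
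\emph{Anosov representations with Lipschitz limit set},
Geom. Topol. \textbf{27} (2023), 3303--3360.

\bibitem{Sch} R. Schneider,
\emph{Convex cones: geometry and probability},
Lecture Notes in Math. \textbf{2319}, Springer, 2022.

\bibitem{Su} D. Sullivan,
\emph{The density at infinity of a discrete group of hyperbolic motions},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{50} (1979), 171--202.

\bibitem{Zi} A. Zimmer,
\emph{A higher-rank rigidity theorem for convex real projective manifolds},
Geom. Topol. \textbf{27} (2023), 2899--2936.

\end{thebibliography}
\end{document}
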